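\documentclass[12pt,leqno]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\back}{\backslash}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}
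\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}

\begin{document}

\title[Cycles in Quaternionic Hyperbolic Manifolds]
{Cycles in Quaternionic Hyperbolic Manifolds and Theta Series of
Skew-Hermitian Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section{Introduction}

Kudla and Millson associated to the arithmetic quotients of the symmetric
spaces of $O(p,q)$, $U(p,q)$ and $Sp(p,q)$ theta series with values in
closed differential forms (\cite{KMI,KMII,KMCan}). The Fourier coefficients
of these series are dual to totally geodesic `special' cycles. One is
therefore led to ask how much of the cohomology the theta series and the
cycles account for.

For the first two families this was answered in low degrees by Bergeron,
Millson and Moeglin. In \cite{BMMO} they proved that the special cycles span
$H^i$ of a compact congruence real hyperbolic $p$-manifold of simple type
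whenever $i<p/3$, together with a version for all $O(p,q)$. In \cite{BMMU}
they treated $U(p,q)$ and deduced the Hodge conjecture for ball quotients of
simple type away from the middle degrees. For the non-compact orthogonal
case see \cite{BLMM}.

For the third family the results known to us are non-vanishing theorems, due
to Millson and Raghunathan \cite{MR} for the cycles and to Li \cite{Li} for
theta lifts. In this paper we settle the spanning question in low degrees for
the compact quotients attached to $Sp(p,q)$. The theta series again exhaust
the cohomology. The cycles do not, and we determine exactly which part they
span.

\vspace{.5cm}

To state the results, let $F\ne\Q$ be a totally real field and $D$ a totally
definite quaternion algebra over $F$. Let $V$ be a hermitian space over $D$
which has signature $(p,q)$ at one real place and is positive definite at
the others. We write $X$ for the symmetric space of $Sp(p,q)$ and put
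\begin{equation}
\cH^i=\varinjlim_{\G}H^i(\G\back X,\C),
\end{equation}
where $\G$ runs over the torsion-free congruence subgroups of $U(V)$. We let
$\cH^i_{sp}\subset\cH^i$ consist of the classes whose harmonic
representative is fixed at every point by the factor $Sp(q)$ of
$Sp(p)\times Sp(q)$.

We begin with $(p,q)=(n,1)$, $n\geq2$, so that $X$ is quaternionic
hyperbolic space, of real dimension $4n$. By arithmeticity
(\cite{Corlette,GS}), every closed manifold modelled on $X$ is commensurable
with one of the manifolds $M=\G\back X$.

\begin{theorem}\label{THA}\hfill

Let $(p,q)=(n,1)$. For $i<n$, the space $\cH^i$ is spanned by cup products
of classes of degree two. The same is true of $\cH^i_{sp}$ for $i<4n/3$.
\end{theorem}

The products come in families. To every non-degenerate skew-hermitian space
$W$ of rank $a$ over $D$ we attach a space $\Theta(W)\subset\cH^{2qa}_{sp}$
of classes of theta series, in such a way that
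\begin{equation}\label{product}
\Theta(W_1\oplus W_2)=\Theta(W_1)\cdot\Theta(W_2).
\end{equation}
Here the right hand side denotes the span of the cup products.

\begin{theorem}\label{THB}\hfill

Let $(p,q)=(n,1)$ and $2a<n$. Then there is an orthogonal decomposition
\[
\cH^{2a}=\bigoplus_{W}\Theta(W)
\]
over the isometry classes of skew-hermitian spaces of rank $a$, and every
summand is non-zero.
\end{theorem}

So in low degrees the cohomology ring is graded by the Witt group of
skew-hermitian forms over $D$. The cycles see only the neutral element of
this group. We write $W_{r,r}$ for the hyperbolic space of rank $2r$.

\begin{theorem}\label{THC}\hfill

Let $(p,q)=(n,1)$ and $0<4r\leq n+1$. The classes of the closed immersed
totally geodesic submanifolds of codimension $4r$ span exactly
$\Theta(W_{r,r})$. This subspace has infinite codimension in $\cH^{4r}$.
\end{theorem}

In particular, for every $n\geq 3$ and on every sufficiently deep congruence
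cover, the quaternionic hyperplanes fail to span $H^4$. This is in contrast
with the real hyperbolic case. The following corollary gives two substitutes.
By an \emph{instanton} we mean a hermitian vector bundle with a unitary
connection whose curvature is fixed pointwise by $Sp(1)$.

\begin{corollary}\label{THD}
Let $(p,q)=(n,1)$ and $0<2a<n$.
\begin{itemize}
\item[(i)] $\cH^{2a}$ is spanned by the products of one special cycle
(possibly of codimension zero) with at most three classes of degree two.
\item[(ii)] For every congruence quotient $M$, the space $H^{2a}(M,\Q)$ is
spanned by the Chern character classes $ch_a$ of instantons on $M$.
\end{itemize}
\end{corollary}

\vspace{.5cm}

We carry out the proofs for all signatures. Let $\cP$ be the ring of
invariant forms on $X$.

\begin{theorem}\label{THE}
Let $p,q\geq1$.
\begin{itemize}
\item[(i)] For $i<\frac13\dim X$ we have
\[
\cH^i_{sp}=\sum_{W}\cP^{\,i-2q\rk W}\cdot\Theta(W).
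\]
Hence $\cH^i_{sp}$ lies in the ring generated by $\cP$ and $\cH^{2q}_{sp}$.
For $i<p$ we have $\cH^i_{sp}=\cH^i$.
\item[(ii)] For $0<2r\leq p$ and $4r\leq p+q$, the products of special
cycles with invariant forms span a subspace of infinite codimension in
$\cH^{4qr}_{sp}$.
\end{itemize}
\end{theorem}

The plan for (i) is that of \cite{BMMO}. One produces a pole of a standard
$L$-function, converts the pole into a theta lift, and then shows as in
Hoffman--He \cite{HH} that one explicit Schwartz form suffices. For the
second step we use the work of Yamana \cite{YSW,Yamana}. Our first step
differs from the one in \cite{BMMO} and needs no description of Arthur
packets for $U(V)$. The archimedean factor of the $L$-function has a pole far
to the right, so the finite part of every non-quadratic twist must vanish at
that point. We then choose a twist for which this zero can only come from a
large $SL_2$ in the Arthur parameter. The idea of playing archimedean poles
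against non-vanishing twists is taken from Luo, Rudnick and Sarnak
\cite{LRS}.

From the trace formula we need only the weak transfer to $GL_N$, as given by
Shin \cite{Shin} following Arthur \cite{Arthur}. It rests on the weighted
fundamental lemma, whose proof has been completed in the preprint of
Halleck-Dub\'e \cite{HD}. Theorem \ref{THC} and Theorem \ref{THE} (ii) do
not use it.

\section{Preliminaries}

We keep $F$, $D$ and $V$ as above, put $m=p+q$, and write $v_0$ for the
place where $V$ is indefinite. Since $F\neq\Q$, the space $V$ is
anisotropic. The group $G=U(V)$ is a simply connected inner form of
$Sp_{2m}$, and $[G]=G(F)\back G(\A)$ is compact. We realize $X$ as the set
of negative quaternionic $q$-planes in $V_{v_0}$. It has dimension $4pq$. We
put
\[
K=Sp(p)\times Sp(q),\qquad
K_\infty=K\times\prod_{v\mid\infty,\,v\neq v_0}G(F_v).
\]
For $K_f\subset G(\A_f)$ compact open and $\G=G(F)\cap K_f$ torsion-free,
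strong approximation gives $M=\G\back X=[G]/K_\infty K_f$.

Let $\mathfrak{g}=\mathfrak{k}+\p$ be the complexified Cartan decomposition
at $v_0$. An $i$-form on $M$ is a $K_\infty$-map
$\bigwedge^i\p\to C^\infty([G]/K_f)$, and we call its values the
\emph{coefficients} of the form. The Laplacian acts on the coefficients
through the Casimir operator. So harmonic projection commutes with the
$K$-endomorphisms of $\bigwedge\p$. Moreover, if the coefficients of a form
lie in a closed $G(\A)$-stable subspace of $L^2([G])$, then so do those of
its harmonic projection. We identify $\cH^i$ with the harmonic forms. It is
an admissible unitary representation of $G(\A_f)$, hence semisimple.

The $G(\A_f)$-invariants in $\cH^{\ast}$ are the invariant forms
$\cP=(\bigwedge\p^{\ast})^K$. This ring is the cohomology of the compact
dual $\check{X}$, the Grassmannian of $q$-planes in $\h^m$. It is generated
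by the symplectic Pontryagin classes of the tautological bundle $\cV$. We
write $e\in\cP^{4q}$ for the Euler class of $\cV$ and note that
\begin{equation}\label{euler}
e^a\neq0\qquad\text{for}\quad 0\leq a\leq p.
\end{equation}

\vspace{.5cm}

We have $\p=\C^{2p}\otimes\C^{2q}$, with weights
$\pm\epsilon_i\pm\epsilon'_j$. Symplectic bases of weight vectors in the two
factors give a basis $X_{\alpha\mu}$ of $\p$, where $1\leq\alpha\leq 2p$ and
$1\leq\mu\leq2q$. We number so that the index $\alpha\leq p$ has weight
$\epsilon_\alpha$, and we let $\omega_{\alpha\mu}$ be the dual basis.

We recall the classification of Vogan and Zuckerman \cite{VZ}. A vector
\[
(x_1\geq\dots\geq x_p\geq0;\;y_1\geq\dots\geq y_q\geq0)
\]
defines a parabolic subalgebra $\mathfrak{q}=\mathfrak{l}+\mathfrak{u}$ and
a unitary representation $A_{\mathfrak{q}}$, and every irreducible unitary
representation with cohomology is of this form. The only $K$-type common to
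$A_{\mathfrak{q}}$ and $\bigwedge\p$ is the one with highest weight
$2\rho(\mathfrak{u}\cap\p)$. It occurs once in $A_{\mathfrak{q}}$ and
determines $A_{\mathfrak{q}}$. In $\bigwedge\p$ it first occurs in degree
$\dim\mathfrak{u}\cap\p$, and there with multiplicity one.

For $0\leq a\leq p$ we write $A_a$ for the representation given by
$x=(1^a,0^{p-a})$ and $y=0$. Its Levi subgroup is $L=U(a)\times Sp(p-a,q)$.
The $K$-type in question is denoted by $\delta_a$. It has highest weight
$2q(\epsilon_1+\dots+\epsilon_a)$ and is generated by
\begin{equation}
\xi_a=\bigwedge_{\alpha\leq a}\;\bigwedge_{\mu}X_{\alpha\mu}
\in\textstyle\bigwedge^{2qa}\p.
\end{equation}
We let $\cH_a\subset\cH^{2qa}$ be the space of harmonic forms of type
$\delta_a$.

\begin{lemma}\label{Lefschetz}
We have
\[
\cH^i_{sp}=\bigoplus_{a}\cP^{\,i-2qa}\cdot\cH_a,
\]
and $\cH^i=\cH^i_{sp}$ for $i<p$.
\end{lemma}

\begin{proof}
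The pair $(i,j)$ contributes $0$ to the coefficient of $\epsilon_j'$ in
$2\rho(\mathfrak{u}\cap\p)$ if $x_i>y_j$ or $x_i=y_j=0$. In all other cases
it contributes $1$ or $2$. So if $Sp(q)$ acts trivially on the $K$-type,
then $\mathfrak{u}\cap\p$ has the weights $\epsilon_i\pm\epsilon'_j$ with
$x_i\neq0$, and the $K$-type is some $\delta_a$. Otherwise $y_1>0$. Then
$\mathfrak{u}\cap\p$ contains the $p$ weights $\epsilon_i+\epsilon_1'$, which
gives the second assertion.

For the first assertion it remains to see that every $K$-map
$\delta_a\to\bigwedge\p$ is the wedge product with an invariant element. Here
we identify $\p$ with $\p^{\ast}$. Let $\xi$ be the image of $\xi_a$. It lies
in the eigenspace of $x=(1^a,0^{p-a})$ for the largest eigenvalue $2qa$, so
$\xi=\xi_a\wedge\xi'$ with $\xi'\in\bigwedge(\mathfrak{l}\cap\p)$. Now $\xi'$
is a highest weight vector of weight zero for $L\cap K$, hence invariant. It
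is thus a cohomology class on the Grassmannian of $q$-planes in $\h^{m-a}$,
and so it is the restriction of some $c\in\cP$. Since $c$ has eigenvalue
zero for $x$, every monomial of $c-\xi'$ contains a factor from
$\mathfrak{u}\cap\p$. Therefore $\xi=\xi_a\wedge c$.
\end{proof}

\section{Special Cycles}

Let $U\subset V$ be a $D$-subspace of rank $r$ which is positive definite at
$v_0$. We put
\begin{equation}
X_U=\{Z\in X:Z\perp U\},\qquad C_U=\G_U\back X_U,
\end{equation}
where $G_U$ is the pointwise stabilizer of $U$ and $\G_U=\G\cap G_U(F)$. Then
$C_U$ is a closed manifold, immersed in $M$ with normal bundle
$\cV^{\oplus r}$. It defines a class $[C_U]\in H^{4qr}(M)$. We let
$\cZ^r\subset\cH^{4qr}$ be the span of these classes, for all $U$ and $\G$.

Under a congruence covering, $[C_U]$ pulls back to a sum of special cycles
and pushes forward to a multiple of one. Hence $\cZ^r\cap H^{\ast}(M)$ is
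spanned by the special cycles of $M$ itself. The space $\cZ^r$ is stable
under $G(F)$ and therefore, by density, under $G(\A_f)$.

\begin{lemma}\label{eulercycle}
For $0\leq r<p$ we have $e\cdot\cZ^r\subset\cZ^{r+1}$.
\end{lemma}

\begin{proof}
For $r=0$ we use an argument of Venkataramana \cite{Venky}. Let $U$ have rank
one. By semisimplicity, $\cZ^1$ contains the projection of $[C_U]$ to $\cP$.
This projection is determined by the periods $\int_{C_U}c$ with $c\in\cP$.
Up to a non-zero factor independent of $c$, these are the periods over the
compact dual $\check{X}_U$. As $\check{X}_U$ is the zero locus of a
transverse section of $\cV$, the projection is a non-zero multiple of $e$.
So $e\in\cZ^1$. For $U$ of arbitrary rank $r<p$, apply this to the hermitian
space $U^{\perp}$ and push forward from $C_U$ to $M$.
\end{proof}

In rank one there are no other cycles of small codimension.

\begin{lemma}\label{allspecial}
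Let $(p,q)=(n,1)$ and $0<4r\leq n+1$. The class of a connected closed
immersed totally geodesic submanifold of $M$ of codimension $4r$ is a
rational multiple of some $[C_U]$.
\end{lemma}

\begin{proof}
Let $Y\subset X$ be a lift of the submanifold. We have $n\geq3$ and
$\dim Y\geq3n-1>\max(2n,4)$. By the classification of totally geodesic
subspaces \cite{CG}, $Y=X_{U'}$ for a positive subspace $U'\subset V_{v_0}$
of rank $r$. We must show that $U'$ is defined over $F$.

Let $\mathfrak{s}$ be the Lie algebra of the Zariski closure of the
stabilizer of $Y$ in $\G$. It is defined over $F$, and at $v_0$ it lies in
$\mathfrak{sp}(n-r,1)\oplus\mathfrak{sp}(r)$. By the Borel density theorem it
projects onto the first summand. The kernel of the second projection is then
an ideal of $\mathfrak{sp}(n-r,1)$, and it is non-zero because $m-r>r$. So
$\mathfrak{sp}(n-r,1)$ is an ideal of $\mathfrak{s}$. After complexification
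it is the only simple ideal of its dimension, and so it is defined over $F$.
The same holds for $U'$, which is the subspace annihilated by it.
\end{proof}

\section{The Theta Series of a Skew-Hermitian Form}

Let $W$ be a non-degenerate skew-hermitian space of rank $a$ over $D$, and
put $G'=U(W)$. Then $(G,G')$ is a dual pair in the symplectic group of
$V\otimes_DW$. We fix an additive character of $\A/F$. The group
$G(\A)\times G'(\A)$ acts in the Weil representation $\omega=\omega_W$, see
\cite{KSplit,YSW}, and each smooth vector $\Phi$ gives a theta function
$\theta_W(g,h;\Phi)$ which is left invariant under $G(F)\times G'(F)$. As
representations of $G(\A)$ we have
\begin{equation}\label{tensor}
\omega_{W_1\oplus W_2}=\omega_{W_1}\otimes\omega_{W_2},\qquad
\overline{\omega_W}=\omega_{-W},
\end{equation}
compatibly with products and complex conjugates of theta functions.

At a real place, $W_v$ has a basis with Gram matrix $i\cdot 1_a$. We call a
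choice of such bases at all real places a \emph{frame}. The connected group
$G'_\infty=\prod_{v\mid\infty}O^{\ast}(2a)$ permutes the frames transitively.
A frame determines a Fock model $\cF$ of $\omega_{v_0}$, see
\cite[\S\S2--3]{Howe}. This is the ring of polynomials in variables
$z_{\alpha j}$ and $w_{\mu j}$, $1\leq j\leq a$, and it has the following
properties.
\begin{itemize}
\item[(F1)] $Sp(p)$ acts on each column $z_j$, and $Sp(q)$ on each column
$w_j$, by the standard representation.
\item[(F2)] After scaling the variables, $X_{\alpha\mu}$ acts as
$\sum_jz_{\alpha j}w_{\mu j}$ plus a linear combination of operators
$\partial^2/\partial z\,\partial w$.
\item[(F3)] The ring $\cF^K$ is generated by the symplectic products
$[z_j,z_k]$ and $[w_j,w_k]$. For each of these quadrics $Q$, some element of
the complexified Lie algebra $\mathfrak{g}'$ of $G'(F_{v_0})$ acts as $Q$
plus a second order operator with constant coefficients.
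\end{itemize}
At the other real places the same holds with $(m,0)$ in place of $(p,q)$.

Consider the $\cF$-valued $1$-form $Y\mapsto\omega(Y)1$ on $\p$. By (F2) it
is
\begin{equation}\label{lambda}
\lambda=\sum_{\mu,j}w_{\mu j}\lambda_{\mu j},\qquad
\lambda_{\mu j}=\sum_\alpha z_{\alpha j}\,\omega_{\alpha\mu}.
\end{equation}
On the pattern of \cite{KMI,KM90} we define
\begin{equation}\label{phi}
\varphi_a=\bigwedge_{j=1}^a\;\bigwedge_{\mu=1}^{2q}\lambda_{\mu j}
\;\in\;\cF\otimes\textstyle\bigwedge^{2qa}\p^{\ast}.
\end{equation}
Since $\lambda$ is $K$-invariant and $K$ acts on the variables $w$ with
determinant one, $\varphi_a$ is $K$-invariant. It does not involve the
variables $w$. So it takes values in $(\bigwedge\p^{\ast})^{Sp(q)}$, and by
(F2) we have
\[
d\varphi_a=\lambda\wedge\varphi_a=0.
\]

\begin{lemma}\label{harmonics}
Let $a\leq p$, and let $\cF(\delta_a)$ be the $\delta_a$-isotypic part of the
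Fock model for a space $W$ of rank $k\leq a$.
\begin{itemize}
\item[(i)] If $k<a$, then $\cF(\delta_a)=0$.
\item[(ii)] If $k=a$, then $\cF(\delta_a)$ is generated under $\mathfrak{g}'$
by the polynomials $\varphi_a(\xi)$ with
$\xi\in\delta_a\subset\bigwedge^{2qa}\p$.
\item[(iii)] At a real place $v\neq v_0$, the $G(F_v)$-invariants are
generated by $1$ under the Lie algebra of $G'(F_v)$.
\end{itemize}
\end{lemma}

\begin{proof}
The argument is Howe's \cite{Howe}. We have $\cF=\cF^K\cdot\mathrm{Harm}$,
where $\mathrm{Harm}$ denotes the $K$-harmonic polynomials. By (F3) and
induction on the degree, every $K$-isotypic part of $\cF$ is generated under
$\mathfrak{g}'$ by its harmonic elements. This gives (iii).

The harmonic polynomials in $z$ decompose under $Sp(p)\times GL_k$ as
\[
\bigoplus_\nu S_{[\nu]}(\C^{2p})\otimes S_\nu(\C^k),
\]
where $\nu$ runs over the partitions with at most $\min(p,k)$ parts
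\cite[\S3.8]{HoweP}. The same holds for $w$. For $\delta_a$ we need
$\nu=((2q)^a)$ in $z$ and the empty partition in $w$. So $\delta_a$ does not
occur in $\mathrm{Harm}$ if $k<a$, and it occurs once if $k=a$. In the latter
case
\[
\varphi_a(\xi_a)=\pm\det\bigl((z_{\alpha j})_{\alpha,j\leq a}\bigr)^{2q}.
\]
This is non-zero, and it is harmonic because the first $a$ basis vectors of
$\C^{2p}$ span an isotropic subspace.
\end{proof}

\vspace{.5cm}

For $h\in G'_\infty$ and a smooth vector $\varphi_f$ in the finite part of
$\omega_W$, we put
\begin{equation}
\theta_W(h,\varphi_f)=\theta_W(\,\cdot\,,h;\varphi_a\otimes1\otimes\varphi_f),
\end{equation}
where $1$ stands for the vacuum vectors at the real places $v\neq v_0$. If
$K_f$ fixes $\varphi_f$, this is a closed $2qa$-form on $M$.

\begin{definition}
We let $\Theta(W)\subset\cH^{2qa}_{sp}$ be the span of the classes of the
forms $\theta_W(h,\varphi_f)$. For $W=0$ we put $\Theta(W)=\C$.
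\end{definition}

A change of frame translates $h$, so $\Theta(W)$ depends only on the isometry
class of $W$. It is a $G(\A_f)$-submodule.

\begin{proposition}\label{multiplicative}
$\Theta(W)$ is spanned by the classes of the forms $\theta_W(1,\varphi_f)$.
Moreover, the product formula \eqref{product} holds.
\end{proposition}

\begin{proof}
For $\g\in G'(F)$ we have
\[
\theta_W(\g_\infty,\varphi_f)=\theta_W(1,\omega(\g_f)^{-1}\varphi_f),
\]
and $\omega(\g_f)$ preserves the $K_f$-fixed vectors. By the Cayley transform,
$G'(F)$ is dense in the connected group $G'_\infty$. The class of
$\theta_W(h,\varphi_f)$ varies continuously with $h$ in the
finite-dimensional space $H^{2qa}(M)$, and the first assertion follows.

For $W=W_1\oplus W_2$ we take the union of frames of $W_1$ and $W_2$. Then
$\varphi_a=\varphi_{a_1}\wedge\varphi_{a_2}$ by \eqref{phi}, and
\eqref{tensor} gives
\[
\theta_W(1,\varphi_{1,f}\otimes\varphi_{2,f})=
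\theta_{W_1}(1,\varphi_{1,f})\wedge\theta_{W_2}(1,\varphi_{2,f}).
\]
Every $\varphi_f$ is a finite sum of such tensors.
\end{proof}

For ball quotients a similar factorization is used by Stover \cite{Stover}.

\vspace{.5cm}

We now relate the hyperbolic spaces $W_{r,r}$ to the cycles.

\begin{proposition}\label{hyperbolic}
We have $e^r\in\Theta(W_{r,r})$ for all $r$, and $\Theta(W_{r,r})=\cZ^r$ for
$r<p$.
\end{proposition}

\begin{proof}
Write $W_{r,r}=D\otimes_FS$, with $S$ symplectic of dimension $2r$ over $F$.
Let $V'$ be $V$ regarded as a quadratic space over $F$ by means of
$\Trd(\;,\;)$. It has signature $(4p,4q)$ at $v_0$, and $X$ embeds in its
symmetric space $X'$. Since $V\otimes_DW_{r,r}=V'\otimes_FS$, the
representation $\omega_{W_{r,r}}$ of $G(\A)$ is the linear action on the
Schwartz space of $V(\A)^r$.

The base point of the Siegel half space gives a frame for which the two dual
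pairs have the same Fock space, with the same spaces of variables $z$ and
$w$. The Fock model formula for the Kudla--Millson form of
$(O(4p,4q),Sp_{2r}(\R))$, see \cite[\S7]{KM90}, is the following. Up to a
constant, it is the exterior product of the coefficients of the variables $w$
in the $1$-form $Y\mapsto\omega(Y)1$. This $1$-form restricts to $\lambda$ on
$\p$. Hence the Kudla--Millson form restricts to a non-zero multiple of
$\varphi_{2r}$. By Proposition \ref{multiplicative}, $\Theta(W_{r,r})$ is
therefore spanned by the restrictions to $X$ of the Kudla--Millson theta
series of genus $r$.

By \cite[Theorems 1 and 2]{KM90}, the class of such a series on a small
congruence quotient $\G'\back X'$ is
\[
\sum_x\varphi_f(x)\,[C'_x]\cdot e^{r-t(x)}\,\mathbf{q}^{T(x)}.
\]
Here $x$ runs over the $\G'$-orbits in $(V')^r$ whose $F$-span is totally
positive definite, $t(x)$ is the dimension of that span, $C'_x$ is the
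corresponding special cycle, and $\mathbf{q}^{T(x)}$ is the exponential
attached to the Gram matrix $T(x)$ of $x$ in $V'$.

Let $U(x)$ be the $D$-span of $x$. A quaternionic subspace is orthogonal to
$x$ in $V'$ if and only if it is orthogonal to $U(x)$ in $V$. So
$X'_x\cap X=X_{U(x)}$ if $U(x)$ is positive definite, and the intersection is
empty otherwise. Totally geodesic submanifolds meet cleanly, and here the
excess bundle is a sum of $t(x)-\rk U(x)$ copies of $\cV$. Hence the $T$-th
Fourier coefficient restricts to
\begin{equation}\label{coefficient}
\sum_{x\in\G\back\Omega_T}\varphi_f(x)\,[C_{U(x)}]\cdot e^{r-\rk U(x)},
\end{equation}
where $\Omega_T$ is the set of $x\in V^r$ with $T(x)=T$ and $U(x)$ positive
definite. The sum is finite. The formula is compatible with pull-back to
coverings, so it holds whenever $K_f$ fixes $\varphi_f$.

Thus $\Theta(W_{r,r})$ is the span of the classes \eqref{coefficient}. For
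$T=0$ we get $\varphi_f(0)e^r$. For $r<p$, Lemma \ref{eulercycle} shows that
$\Theta(W_{r,r})\subset\cZ^r$.

Conversely, let $x$ be a basis of a positive definite subspace $U$ of rank
$r<p$, and put $T=T(x)$. Choose a $K_f$-stable compact open set containing
$x$, and let $x=x_1,\dots,x_l$ represent the $\G$-orbits of its points in
$\Omega_T$. Suppose that $x_i=kx$ with $k\in K_f$. By Witt's theorem
$x_i=\g x$ for some $\g\in G(F)$. Since $r<p$, strong approximation applies
to $G_U$, and we may write $\g^{-1}k=\g'k'$ with $\g'\in G_U(F)$ and
$k'\in K_f$. Then $\g\g'\in\G$ carries $x$ to $x_i$, so $i=1$. Hence the
compact set $K_fx$ is disjoint from $K_fx_i$ for $i>1$. We can thus choose
$\varphi_f$ so that \eqref{coefficient} reduces to the single term $[C_U]$.
\end{proof}

\begin{corollary}\label{nonzero}
If $\rk W\leq p$, then $\Theta(W)\neq0$.
\end{corollary}

\begin{proof}
Let $a=\rk W$. The space $W\oplus(-W)$ is hyperbolic. So
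$\Theta(W)\cdot\Theta(-W)$ contains $e^a$, which is non-zero by
\eqref{euler}.
\end{proof}

\section{The Span of the Special Cycles}

Let $\cA(W)\subset L^2([G])$ be the closure of the space of functions
$\theta_W(\,\cdot\,,1;\Phi)$. It is stable under $G(\A)$, and $\cA(0)=\C$. We
show that in small rank these spaces separate the Witt classes. For unitary
groups a uniqueness statement of this kind appears in
\cite[Appendix B]{Liu}.

\begin{proposition}\label{orthogonal}
Suppose that $\rk W+\rk W'\leq m$ and that $W\oplus(-W')$ is not hyperbolic.
Then $\cA(W)$ and $\cA(W')$ are orthogonal. Consequently so are
$\cP\cdot\Theta(W)$ and $\cP\cdot\Theta(W')$.
\end{proposition}

\begin{proof}
For a skew-hermitian space $Y$ put
\[
I_Y(h;\Phi)=\int_{[G]}\theta_Y(g,h;\Phi)\,dg.
\]
By \eqref{tensor} it suffices to show that $I_Y=0$ if $Y$ is not hyperbolic
and has rank $k\leq m$. Let $Y$ be a counterexample of minimal rank. Then
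$k\geq1$.

We first apply the tower argument of Rallis \cite{Rallis}. Take an isotropic
subspace of $Y$ of rank $j>0$ and write $Y=Y'\oplus W_{j,j}$. In the mixed
model, $\Phi$ is a function of $x\in V(\A)^j$ with values in $\omega_{Y'}$.
The unipotent radical of the corresponding parabolic contains the group of
hermitian $j\times j$ matrices. Integration over this subgroup retains only
the terms with $(x,x)=0$. As $V$ is anisotropic, this means $x=0$, and that
term is invariant under the whole unipotent radical. So the constant term of
$I_Y$ is a value of $I_{Y'}$, which vanishes by minimality. Thus
$I_Y(\,\cdot\,;\Phi)$ is cuspidal, and in particular bounded.

Choose a pure tensor $\Phi$ with $I_Y(1;\Phi)\neq0$. Let $v$ be a finite
place at which all data are unramified and $U(Y)(F_v)$ is the split group
$O(k,k)$. There are infinitely many such places. In the Schr\"odinger model
at $v$, the group $G(F_v)=Sp_{2m}(F_v)$ acts linearly. By Rallis's theorem on
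coinvariants, see \cite[Ch.~3, \S IV]{MVW}, every $G(F_v)$-invariant
functional factors through
\[
\Phi_v\longmapsto\bigl(h\mapsto(\omega(h)\Phi_v)(0)\bigr).
\]
This map takes values in the representation induced, without normalization,
from the character $|\det|^m$ of the Siegel parabolic of $O(k,k)$. Hence
$I_Y(\,\cdot\,;\Phi)$ is an eigenfunction of the spherical Hecke algebra at
$v$ with exponents
\[
(m,\,m-1,\dots,m-k+1).
\]
Averaging its restriction to $O(k,k)$ on the left over the hyperspecial
subgroup, we find that the zonal spherical function with these exponents is
bounded. By \cite[\S4.7]{Macdonald} this requires the exponents to lie in the
convex hull of the Weyl orbit of $\rho=(k-1,\dots,0)$. This is impossible,
since $m>k-1$.

The last assertion follows because the harmonic forms in $\cP\cdot\Theta(W)$
have their coefficients in $\cA(W)$.
\end{proof}

\begin{theorem}\label{failure}(Theorem \ref{THE} (ii))\hfill

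Let $0<2r\leq p$ and $4r\leq m$. Then
$\sum_{t\leq r}\cP^{4q(r-t)}\cdot\cZ^t$ has infinite codimension in
$\cH^{4qr}_{sp}$.
\end{theorem}

\begin{proof}
The algebra $D$ contains infinitely many non-isomorphic quadratic extensions
of $F$. So the reduced norms of pure quaternions fill infinitely many square
classes. Hence there are infinitely many isometry classes of non-hyperbolic
spaces $W$ of rank $2r$, distinguished by their discriminants. The spaces
$\Theta(W)\subset\cH^{4qr}_{sp}$ are non-zero by Corollary \ref{nonzero}. By
Proposition \ref{orthogonal} they are orthogonal to each other and to
$\cP\cdot\cZ^t=\cP\cdot\Theta(W_{t,t})$ for all $t\leq r$.
\end{proof}

For $(p,q)=(n,1)$ the condition $0<4r\leq n+1$ implies $2r\leq n$. So Theorem
\ref{THC} follows from Lemma \ref{allspecial}, Proposition \ref{hyperbolic}
and Theorem \ref{failure}.

\section{The Pole of the Standard $L$-Function}

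In this section we show that the automorphic representations which contribute
to $\cH_a$ come from spaces $W$ of rank at most $a$. We first state the three
results on which this depends. Let $\pi\subset L^2([G])$ be irreducible. It is
cuspidal, since $G$ is anisotropic. For $b\geq1$ we put
\[
J(b)=\{\tfrac{b-1}2,\tfrac{b-3}2,\dots,\tfrac{1-b}2\}.
\]

\begin{theorem}[{\cite[\S2.5]{Shin}, with \cite{HD}}]\label{transfer}\hfill

Suppose that $\pi$ has the infinitesimal character of the trivial
representation at every real place. Then there is a collection of pairs
$(\tau_i,b_i)$, stable under taking contragredients, with $\tau_i$ a unitary
cuspidal representation of $GL_{n_i}(\A)$ and $\sum n_ib_i=2m+1$, such that
the isobaric sum of the representations
\[
\tau_i\otimes|\det|^j,\qquad j\in J(b_i),
\]
has the Satake parameters of $\pi$ at almost all places and has infinitesimal
character $(m,m-1,\dots,-m)$ at every real place.
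\end{theorem}

For a Hecke character $\chi$ of finite order, the doubling method defines
local factors $L(s,\pi_v\times\chi_v)$ at all places. They have no zeros, and
at the unramified places they are the standard factors of degree $2m+1$. We
write $L(s,\pi\times\chi)$ for their product over all places. It is
meromorphic on $\C$.

\begin{theorem}[{\cite[\S\S5, 9, 10]{Yamana}, \cite{YSW}}]\label{doubling}\hfill
\begin{itemize}
\item[(i)] If $\pi_v$ is the Langlands quotient of the representation induced
from $\sigma_1\otimes\dots\otimes\sigma_l\otimes\pi_0$, then
\[
L(s,\pi_v\times\chi_v)=L(s,\pi_0\times\chi_v)\prod_{j}
L(s,\sigma_j\otimes\chi_v)L(s,\sigma_j^{\vee}\otimes\chi_v),
\]
with the factors of Godement and Jacquet in the product.
\item[(ii)] If $\chi^2\neq1$, then $L(s,\pi\times\chi)$ is entire.
\item[(iii)] If $L(s,\pi\times\chi)$ has a pole at $s=m+1-k$ for an integer
$0\leq k\leq m$, then $\pi$ has a non-zero theta lift to a skew-hermitian
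space of rank at most $k$. Equivalently, $\pi$ is not orthogonal to $\cA(W)$
for some $W$ with $\rk W\leq k$.
\end{itemize}
\end{theorem}

\begin{theorem}[{\cite[Theorem A]{FH}}]\label{twists}\hfill

Let $\tau$ be a unitary cuspidal representation of $GL_2(\A)$ which is not
self-contragredient, and let $S$ be a finite set of places. Then there is a
quadratic character $\eta$, trivial at the places in $S$, with
$L(\frac12,\tau\otimes\eta)\neq0$.
\end{theorem}

\vspace{.5cm}

\begin{lemma}\label{archpole}
Let $a<p$. If $\chi_{v_0}$ has finite order, then
$L(s,A_a\times\chi_{v_0})$ has a pole at $s=m-a-1$.
\end{lemma}

\begin{proof}
The Langlands data of $A_a$ are given in \cite[Theorem 6.16]{VZ}. The Levi
subgroup is $GL_1(\h)^l\times Sp(p-l,q-l)$ with $l=\min(p-a,q)\geq1$. On
$GL_1(\h)^l$ the data agree with those of the trivial representation of
$Sp(p-a,q)$. In particular $\sigma_1=\Nrd^{\nu}$ with $\nu=m-a-\frac12$. The
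reduced norm is positive, so $\chi_{v_0}$ is trivial on it and
\[
L(s,\sigma_1^{\vee}\otimes\chi_{v_0})=\Gamma_{\C}(s-\nu+\tfrac12).
\]
Now apply Theorem \ref{doubling} (i).
\end{proof}

\begin{theorem}\label{thetalift}\hfill

Let $0<3a<2p$. Suppose that $\pi_{v_0}=A_a$ and that $\pi_v$ is trivial at
the other real places. Then $\pi$ is not orthogonal to $\cA(W)$ for some $W$
of rank at most $a$.
\end{theorem}

\begin{proof}
Put $s_0=m-a-1$. From $3a<2p\leq 2m-2$ we get $a<p$ and
\begin{equation}\label{range}
s_0\geq m/3.
\end{equation}
Let $(\tau_i,b_i)$ be as in Theorem \ref{transfer}.

\emph{Step 1: the real places.} Let $v$ be real, and let $z^t\bar{z}^{t'}$ be
a character of $\C^{\times}$ in the parameter of $\tau_{i,v}$. The numbers
$t+j$ and $t'+j$ are integers for $j\in J(b_i)$, so $t+t'\in\Z$. On the other
hand $|t+t'|<1$, because $\tau_{i,v}$ is unitary and generic. Thus $t'=-t$.
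(This is Clozel's purity lemma \cite{Clozel}.) So the parameter of
$\tau_{i,v}$ is a sum of characters $1$ or $\mathrm{sgn}$ and of
two-dimensional representations $I(t)$ induced from $(z/\bar{z})^t$ with
$t>0$.

A character contributes the string of integers $J(b_i)$ to the infinitesimal
character, and this string contains $0$. Since $0$ occurs only once and
$2m+1$ is odd, there is exactly one character in all. Hence exactly one
$n_i$, say $n_0$, is odd. The character belongs to $\tau_0$, and $b_0$ is
odd. A summand $I(t)$ contributes the two strings $\pm t+J(b_i)$. If one of
them contained $0$, both would. Therefore
\begin{equation}\label{positive}
t+j\geq1\qquad\text{for all}\quad j\in J(b_i).
\end{equation}

\emph{Step 2: the choice of a twist.} Call $i$ \emph{exceptional} if $b_i$ is
even and $b_i\geq2s_0$. By \eqref{range}, the sum of the $n_i$ over the
exceptional indices is at most $(2m+1)/(2s_0)<4$. These $n_i$ are even. So
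there is at most one exceptional index, and for it $n_i=2$.

Let $S$ be a finite set of places which contains the real places and at least
one finite place. We take it so large that outside $S$ all data are
unramified and the Satake parameters match. By the Grunwald--Wang theorem
there is a Hecke character $\chi$ of finite order such that:
\begin{itemize}
\item[(a)] at each real place $v$, the unique character in the parameter of
$\tau_{0,v}\otimes\chi_v$ is $\mathrm{sgn}$;
\item[(b)] at each finite $v\in S$, the character $\chi_v^4$ is so highly
ramified that, for all $i$, we have $L(s,\tau_{i,v}\otimes\chi_v)=1$, and for
$n_i=2$ the central character of $\tau_{i,v}\otimes\chi_v$ has non-trivial
square.
\end{itemize}
In particular $\chi^2\neq1$. By Theorem \ref{twists} we can multiply $\chi$
by a quadratic character which is trivial at $S$ and arrange in addition:
\begin{itemize}
\item[(c)] $L(\frac12,\tau_i\otimes\chi)\neq0$ if $i$ is exceptional.
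\end{itemize}

\emph{Step 3: a forced zero.} Let $S'$ consist of $S$ and the places where
$\chi$ ramifies. The function $L(s,\pi\times\chi)$ is entire, its factor at
$v_0$ has a pole at $s_0$ by Lemma \ref{archpole}, and no local factor has a
zero. Hence the partial $L$-function $L^{S'}(s,\pi\times\chi)$ vanishes at
$s_0$. The local factors of $\tau_i\otimes\chi$ at the finite places of $S'$
are equal to $1$, so
\[
L^{S'}(s,\pi\times\chi)=\prod_i\prod_{j\in J(b_i)}
L_{\mathrm{fin}}(s+j,\tau_i\otimes\chi).
\]
Therefore $L_{\mathrm{fin}}(u,\tau_i\otimes\chi)=0$ for some $i$ and some
$u=s_0+j\in\frac12\Z$ with $j\in J(b_i)$.

If $u=\frac12$, then $i$ is exceptional, which contradicts (c). So $u\geq1$
or $u\leq0$. At such points the completed $L$-function of $\tau_i\otimes\chi$
does not vanish, by \cite{JS1,JS2} and the functional equation. Hence one of
its archimedean factors has a pole at $u$. By (a) these factors are
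$\Gamma_{\C}(s+t)$ and, for $i=0$, also $\Gamma_{\R}(s+1)$. The former are
finite at $s=u$ by \eqref{positive}. So $i=0$ and $s_0+j+1\leq0$, which gives
\begin{equation}\label{large}
b_0\geq2s_0+3.
\end{equation}

\emph{Step 4: the pole.} By \eqref{range} and \eqref{large} we have
$3b_0>2m+1$. Thus $n_0=1$, and by self-duality $\tau_0$ is a character with
$\tau_0^2=1$. For $i\neq0$ we have $n_i\geq2$, so
$b_i\leq\frac12(2m+1-b_0)<b_0$. Consider
\[
L^S(s,\pi\times\tau_0)=\prod_{j\in J(b_0)}\zeta_F^S(s+j)\cdot
\prod_{i\neq0}\prod_{j\in J(b_i)}L^S(s+j,\tau_i\otimes\tau_0)
\]
at the point $s_1=(b_0+1)/2$. One factor is $\zeta_F^S$ at $1$. All the others
are evaluated to the right of $1$, where they converge absolutely
\cite{JS2}. So $L^S(s,\pi\times\tau_0)$ has a pole at $s_1$, and so does
$L(s,\pi\times\tau_0)$. By \eqref{large} we have $m+1-a\leq s_1\leq m+1$. The
theorem now follows from Theorem \ref{doubling} (iii).
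\end{proof}

\section{The Cohomology in Low Degrees}

It remains to pass from arbitrary theta functions to the closed forms of
Section 4.

\begin{proposition}\label{primitive}
Let $0<3a<2p$. The orthogonal projection
\[
\sum_{\rk W=a}\Theta(W)\longrightarrow\cH_a
\]
is surjective.
\end{proposition}

\begin{proof}
Suppose not. Since $\cH_a$ is admissible and unitary, it then contains an
irreducible $G(\A_f)$-submodule $N$ which is orthogonal to $\Theta(W)$ for all
$W$ of rank $a$. The coefficients of the forms in $N$ generate an irreducible
representation $\pi\subset L^2([G])$ as in Theorem \ref{thetalift}. As
$\delta_a$ occurs once in $A_a$, the module $N$ consists of all $2qa$-forms of
type $\delta_a$ with coefficients in $\pi$.

Let $\pr$ be the orthogonal projection onto $\pi$. By Theorem
\ref{thetalift}, the map
\begin{equation}\label{intertwiner}
\Phi\longmapsto\pr\theta_W(\,\cdot\,,1;\Phi)
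\end{equation}
is non-zero for some $W$ of rank $k\leq a$. By continuity it is non-zero on
the vectors whose real components lie in the Fock models. By irreducibility
these vectors map onto the smooth $K_\infty$-finite vectors of $\pi$. So
\eqref{intertwiner} is non-zero on the part which has type $\delta_a$ at
$v_0$ and is invariant at the other real places.

Lemma \ref{harmonics} now shows that $k=a$. It also shows that for some
$\xi\in\delta_a$ and some $\varphi_f$, the function
\[
h\longmapsto\pr\theta_W(\,\cdot\,,h;\varphi_a(\xi)\otimes1\otimes\varphi_f)
\]
on $G'_\infty$ has a non-zero derivative of some order at $h=1$. Choose $h$ at
which the function is non-zero. Let $\eta$ be the form obtained by applying
$\pr$ to the coefficients of the $\delta_a$-component of
$\theta_W(h,\varphi_f)$. Then $\eta$ is a non-zero element of $N$, and
\[
\langle\theta_W(h,\varphi_f),\eta\rangle=\langle\eta,\eta\rangle\neq0.
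\]
Since $\eta$ is harmonic, the left hand side depends only on the class of
$\theta_W(h,\varphi_f)$. This contradicts the choice of $N$.
\end{proof}

\begin{theorem}\label{main}(Theorem \ref{THE} (i))\hfill

For $3i<4pq$ we have
\[
\cH^i_{sp}=\sum_{W}\cP^{\,i-2q\rk W}\cdot\Theta(W),
\]
and this space lies in the ring generated by $\cP$ and $\cH^{2q}_{sp}$.
\end{theorem}

\begin{proof}
By Lemma \ref{Lefschetz} it suffices to show that
$\cH_a\subset\sum_W\cP\cdot\Theta(W)$ whenever $2qa\leq i$. For such $a$ we
have $3a<2p$. The case $a=0$ is trivial. For $a>0$, Proposition
\ref{primitive} and Lemma \ref{Lefschetz} give
\[
\cH_a\subset\sum_{\rk W=a}\Theta(W)+\sum_{b<a}\cP\cdot\cH_b,
\]
and we conclude by induction. Every $W$ is an orthogonal sum of spaces of rank
one, so the last assertion follows from \eqref{product}.
\end{proof}

\vspace{.5cm}

From now on let $(p,q)=(n,1)$. Then $\cP$ is generated by $e$. By Propositions
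\ref{multiplicative} and \ref{hyperbolic} we have
$e^r\cdot\Theta(W)\subset\Theta(W\oplus W_{r,r})$. So in degrees below $4n/3$,
Theorem \ref{main} says that $\cH_{sp}^{\ast}$ has no odd part and that
\begin{equation}\label{rankone}
\cH^{2a}_{sp}=\sum_{\rk W=a}\Theta(W).
\end{equation}
Together with \eqref{product} and Lemma \ref{Lefschetz}, this proves Theorem
\ref{THA}.

By Witt's cancellation theorem, two spaces $W$ and $W'$ of the same rank are
isometric if and only if $W\oplus(-W')$ is hyperbolic. So for $2a<n$ the
summands in \eqref{rankone} are mutually orthogonal by Proposition
\ref{orthogonal}. They are non-zero by Corollary \ref{nonzero}. This proves
Theorem \ref{THB}.

\begin{proof}[Proof of Corollary \ref{THD}]
(i) A skew-hermitian space over $D$ of rank at least four is isotropic at
every place, and hence isotropic \cite[Ch.~10, \S\S3--4]{Scharlau}. So
$W=W_{r,r}\oplus W_0$ with $\rk W_0\leq3$, and
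$\Theta(W)=\cZ^r\cdot\Theta(W_0)$. Now diagonalize $W_0$ and use Theorem
\ref{THB}.

(ii) Let $c\in H^{2a}(M,\Q)$. Cup products are defined over $\Q$. So by
Theorem \ref{THA} and polarization there is a congruence covering $f:M'\to M$
such that $f^{\ast}c$ is a rational combination of powers $c_1(\mathcal{L})^a$,
with $\mathcal{L}$ a complex line bundle on $M'$. Give each $\mathcal{L}$ a
unitary connection with harmonic curvature. Since $2<n$, this curvature is
fixed by $Sp(1)$, by Lemma \ref{Lefschetz}. The direct image
$f_{\ast}\mathcal{L}$ is then an instanton on $M$, and
\[
a!\,ch_a(f_{\ast}\mathcal{L})=f_{\ast}\bigl(c_1(\mathcal{L})^a\bigr).
\]
The assertion follows from $f_{\ast}f^{\ast}c=(\deg f)\,c$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Arthur}
J. Arthur, \emph{The Endoscopic Classification of Representations: Orthogonal
and Symplectic Groups}, AMS Colloquium Publ. \textbf{61}, 2013.

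\bibitem{BLMM}
N. Bergeron, Z. Li, J. Millson and C. Moeglin, \emph{The Noether--Lefschetz
conjecture and generalizations}, Invent. Math. \textbf{208} (2017), 501--552.

\bibitem{BMMU}
N. Bergeron, J. Millson and C. Moeglin, \emph{The Hodge conjecture and
arithmetic quotients of complex balls}, Acta Math. \textbf{216} (2016),
1--125.

\bibitem{BMMO}
N. Bergeron, J. Millson and C. Moeglin, \emph{Hodge type theorems for
arithmetic manifolds associated to orthogonal groups}, Int. Math. Res. Not.
(2017), no. 15, 4495--4624.

\bibitem{CG}
S. S. Chen and L. Greenberg, \emph{Hyperbolic spaces}, in: Contributions to
Analysis, Academic Press, 1974, 49--87.

\bibitem{Clozel}
L. Clozel, \emph{Motifs et formes automorphes: applications du principe de
fonctorialit\'e}, in: Automorphic Forms, Shimura Varieties, and
$L$-functions I, Academic Press, 1990, 77--159.

\bibitem{Corlette}
K. Corlette, \emph{Archimedean superrigidity and hyperbolic geometry}, Ann. of
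Math. \textbf{135} (1992), 165--182.

\bibitem{FH}
S. Friedberg and J. Hoffstein, \emph{Nonvanishing theorems for automorphic
$L$-functions on $GL(2)$}, Ann. of Math. \textbf{142} (1995), 385--423.

\bibitem{GS}
M. Gromov and R. Schoen, \emph{Harmonic maps into singular spaces and $p$-adic
superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES
\textbf{76} (1992), 165--246.

\bibitem{HD}
C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups},
preprint (2026), arXiv:2611.26750.

\bibitem{HH}
J. W. Hoffman and H. He, \emph{Picard groups of Siegel modular $3$-folds and
$\theta$-liftings}, J. Lie Theory \textbf{22} (2012), 769--801.

\bibitem{Howe}
R. Howe, \emph{Transcending classical invariant theory}, J. Amer. Math. Soc.
\textbf{2} (1989), 535--552.

\bibitem{HoweP}
R. Howe, \emph{Perspectives on invariant theory: Schur duality,
multiplicity-free actions and beyond}, in: The Schur Lectures (1992), Israel
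Math. Conf. Proc. \textbf{8}, 1995, 1--182.

\bibitem{JS1}
H. Jacquet and J. Shalika, \emph{A non-vanishing theorem for zeta functions of
$GL_n$}, Invent. Math. \textbf{38} (1976), 1--16.

\bibitem{JS2}
H. Jacquet and J. Shalika, \emph{On Euler products and the classification of
automorphic representations I}, Amer. J. Math. \textbf{103} (1981), 499--558.

\bibitem{KSplit}
S. Kudla, \emph{Splitting metaplectic covers of dual reductive pairs}, Israel
J. Math. \textbf{87} (1994), 361--401.

\bibitem{KMI}
S. Kudla and J. Millson, \emph{The theta correspondence and harmonic forms I},
Math. Ann. \textbf{274} (1986), 353--378.

\bibitem{KMII}
S. Kudla and J. Millson, \emph{The theta correspondence and harmonic forms
II}, Math. Ann. \textbf{277} (1987), 267--314.

\bibitem{KMCan}
S. Kudla and J. Millson, \emph{Tubes, cohomology with growth conditions and an
application to the theta correspondence}, Canad. J. Math. \textbf{40} (1988),
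1--37.

\bibitem{KM90}
S. Kudla and J. Millson, \emph{Intersection numbers of cycles on locally
symmetric spaces and Fourier coefficients of holomorphic modular forms in
several complex variables}, Publ. Math. IH\'ES \textbf{71} (1990), 121--172.

\bibitem{Li}
J.-S. Li, \emph{Non-vanishing theorems for the cohomology of certain
arithmetic quotients}, J. reine angew. Math. \textbf{428} (1992), 177--217.

\bibitem{Liu}
Y. Liu, \emph{Fourier--Jacobi cycles and arithmetic relative trace formula},
Cambridge J. Math. \textbf{9} (2021), 1--147.

\bibitem{LRS}
W. Luo, Z. Rudnick and P. Sarnak, \emph{On Selberg's eigenvalue conjecture},
Geom. Funct. Anal. \textbf{5} (1995), 387--401.

\bibitem{Macdonald}
I. G. Macdonald, \emph{Spherical Functions on a Group of $p$-adic Type}, Publ.
Ramanujan Institute \textbf{2}, Madras, 1971.

\bibitem{MR}
J. Millson and M. S. Raghunathan, \emph{Geometric construction of cohomology
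for arithmetic groups I}, Proc. Indian Acad. Sci. Math. Sci. \textbf{90}
(1981), 103--123.

\bibitem{MVW}
C. Moeglin, M.-F. Vign\'eras and J.-L. Waldspurger, \emph{Correspondances de
Howe sur un corps $p$-adique}, Lecture Notes in Math. \textbf{1291}, Springer,
1987.

\bibitem{Rallis}
S. Rallis, \emph{On the Howe duality conjecture}, Compositio Math. \textbf{51}
(1984), 333--399.

\bibitem{Scharlau}
W. Scharlau, \emph{Quadratic and Hermitian Forms}, Springer, 1985.

\bibitem{Shin}
S. W. Shin, \emph{Weak transfer from classical groups to general linear
groups}, Essential Number Theory \textbf{3} (2024), 19--62.

\bibitem{Stover}
M. Stover, \emph{Cohomological nonvanishing for algebraic fundamental groups
of ball quotients}, preprint (2025), arXiv:2508.20847.

\bibitem{Venky}
T. N. Venkataramana, \emph{Cohomology of compact locally symmetric spaces},
Compositio Math. \textbf{125} (2001), 221--253.

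\bibitem{VZ}
D. Vogan and G. Zuckerman, \emph{Unitary representations with non-zero
cohomology}, Compositio Math. \textbf{53} (1984), 51--90.

\bibitem{YSW}
S. Yamana, \emph{On the Siegel--Weil formula for quaternionic unitary groups},
Amer. J. Math. \textbf{135} (2013), 1383--1432.

\bibitem{Yamana}
S. Yamana, \emph{$L$-functions and theta correspondence for classical groups},
Invent. Math. \textbf{196} (2014), 651--732.

\end{thebibliography}
\end{document}
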